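\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\n}[1]{\|#1\|_2}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\widetilde}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Entropy bounds for free quantum group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $N$ large the factor $L^\infty(O_N^+)$ embeds into a free group factor, and has $1$-bounded entropy at least of order $N^{1/5}$. This entropy being known to be finite, these factors have trivial fundamental group, and fall into infinitely many isomorphism classes. The embedding and the triviality of the fundamental group hold as well for the quantum permutation groups $S_{N^2}^+$.
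\end{abstract}
\maketitle

\section*{Introduction}

The orthogonal and symmetric groups have free analogues $O_N^+$ and $S_N^+$, constructed by Wang (\cite{wa1}, \cite{wa2}). Their Haar functionals are traces, and produce von Neumann algebras $L^\infty(O_N^+)$ and $L^\infty(S_N^+)$. These are non-amenable ${\rm II}_1$ factors, for $N\geq 3$ and $N\geq 8$ respectively (\cite{vv}, \cite{br2}).

The factors $L^\infty(O_N^+)$ resemble the free group factors. They have the Haagerup property, and are weakly amenable, strongly solid and Connes embeddable. See \cite{br1}, \cite{fre}, \cite{iso}, \cite{bcv}, \cite{behy}.

They are not free group factors, however. Brannan and Vergnioux showed in \cite{bv} that they are strongly $1$-bounded in the sense of Jung \cite{ju}. In terms of the $1$-bounded entropy $h$ of Hayes \cite{ha1}, this means that $h<\infty$. The same holds for $S_{N^2}^+$, by \cite{behy}.

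Two basic questions remain. Does the factor $L^\infty(O_N^+)$ depend on $N$? What is its fundamental group? To our knowledge no two of these factors have been distinguished, none of their fundamental groups is known, and $h=0$ has not been excluded.

We show here that for $N$ large there is an embedding $L^\infty(O_N^+)\subset L(\FF_\infty)$, and that the following estimate holds, with $C$ an absolute constant.
$$h(L^\infty(O_N^+))\geq C^{-1}N^{1/5}$$

It follows that the fundamental group is trivial for $N$ large, and that each $L^\infty(O_N^+)$ is isomorphic to only finitely many of the others. We do not separate every pair, and our threshold for $N$ is not explicit.

Our setting is reminiscent of the work of Banica and Bichon \cite{bb} on free wreath products. There a quantum group acts on a free product of copies of an algebra, and the Haar functional is studied by combining free probability with Temperley-Lieb diagrams. Here we let $O_N^+$ act on a free product of copies of a circular system, and we look inside it for an equivariant unitary matrix with self-adjoint entries. Equivariance forces such a matrix to have the Haar distribution. It also makes Temperley-Lieb computations available for approximate solutions.

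Several ideas are borrowed. Making two submanifolds meet by a second variation argument goes back to Frankel \cite{fra}, and descent along negative directions of a Hessian is used by Montanari and Subag \cite{ms} for solving random equations. Our linearised operator is a version of the edge reversing operator of Vergnioux (\cite{ve1}, \cite{ve2}), which is also central in \cite{bv}. Our test vectors come from functions on the boundary constructed in \cite{vv}. Quantum invariant families of matrices are studied by Curran and Speicher in \cite{cs}.

The plan is as follows. In 1 we fix notations, and in 2 we set up a variational problem. In 3 and 4 we construct test vectors. In 5 and 6 we use them for showing that almost stable points are very good approximate solutions. In 7 we deduce the embedding, and in 8 the entropy bound and its consequences.

\section{Formalism}

Throughout the paper $C$ denotes a positive absolute constant, which may change from line to line, and $N$ is larger than a suitable absolute constant.

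For matrices over a $*$-algebra we write $A^t$ for the transpose, $\bar A=(A_{ij}^*)$ and $(A\otimes B)_{iI,jJ}=A_{ij}B_{IJ}$. The sum of diagonal entries is $\Tr$, and for $N\times N$ matrices we put $\tr=N^{-1}\Tr$.

Let $(P,\tau)$ be a tracial von Neumann algebra. For matrices over $L^2(P)$ we use the following scalar product, where $d$ is the larger of the dimensions of the row and column spaces.
$$\ip AB=\frac1d\sum\tau(A_{IJ}^*B_{IJ})$$

The corresponding norm is $\n\cdot$, and $\|\cdot\|$ is the operator norm. For $A\in M_N(P)$ we write $\tau(A)$ for $\tau(\tr A)$.

The algebra of $O_N^+$ is generated by self-adjoint elements $o_{ij}$, with the relations making $o$ unitary. By \cite{ba1} the intertwiners between tensor powers of $o$ are spanned by Temperley-Lieb diagrams, built from $\cup=\sum e_i\otimes e_i$ and $\cap=\cup^*$. The irreducible corepresentations are $o^k=o^{\otimes k}p_k$, where $p_k$ is the Jones-Wenzl projection. We call $k$ the spin.

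Let $X_k$ be the range of $p_k$, and $d_k$ its dimension. We have $Nd_k=d_{k+1}+d_{k-1}$, with $d_{-1}=0$ and $d_0=1$, so $N-1\leq d_{k+1}/d_k\leq N$. The partial trace of $p_k$ over its first or last leg is $(d_k/d_{k-1})p_{k-1}$. Thus the following map $X_{k-1}\to\CC^N\otimes X_k$ is an isometry.
$$\iota_k=\sqrt{d_{k-1}/d_k}\,(1\otimes p_k)(\cup\otimes 1)$$

With the convention $\iota_0=0$, it satisfies
\begin{equation}\label{iota}
1\otimes p_k=p_{k+1}+\iota_k\iota_k^*,\qquad \|(\cap\otimes 1)(1\otimes\iota_k)\|=\sqrt{d_{k-1}/d_k}.
\end{equation}

If $\pi$ is a unitary corepresentation on a Hilbert space $H$, we can apply the first formula to each irreducible summand. This splits $\CC^N\otimes H$ into a plus part, where the spin has increased, and a minus part.

\begin{lemm}\label{plus}
If $B\geq 0$ commutes with $o\otimes\pi$ then
$$\ip\zeta{B\zeta}\leq 2\ip\zeta{(1\otimes\tr B)\zeta}$$
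for any $\zeta$ in the plus part.
\end{lemm}

\begin{proof}
The operator $\tr B$ commutes with $\pi$, and plus parts of distinct isotypic components are disjoint. So we may assume $H=X_k\otimes K$. The compressions of $B$ to the two parts, and $\tr B$, are then given by positive operators $B_+,B_-,b$ on $K$, and we have $d_{k+1}B_++d_{k-1}B_-=Nd_kb$.
\end{proof}

Assume now that $P$ carries a trace preserving coaction $\alpha$ of $O_N^+\times O_N^+$. Its two components are called row and column coactions.

\begin{defi}
A tensor of type $(m,n)$ is a family $Y_{IJ}\in L^2(P)$, with $I,J$ multi-indices of lengths $m,n$, such that
$$\alpha(Y_{IJ})=\sum Y_{I'J'}\otimes(o^{\otimes m})_{I'I}\otimes(o^{\otimes n})_{J'J}.$$
A letter is a tensor of type $(1,1)$ with entries in $P$.
\end{defi}

Tensors are stable under products, under Temperley-Lieb maps applied to the row or column indices, and under adjoints, which reverse the order of indices. Tensors of type $(0,2)$ are regarded as $N\times N$ matrices, and the bounded ones form a von Neumann algebra. If $A,B$ are letters then $\bar A$ is a letter, and $A^*B$ and $A^tB$ have type $(0,2)$.

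We will use Schur orthogonality in the following form. If $Y=p_mYp_n$ and $Y'=p_{m'}Y'p_{n'}$ are tensors, their entries are orthogonal unless $(m,n)=(m',n')$. In that case, in real orthonormal bases of $X_m$ and $X_n$, the number $\tau(Y_{IJ}^*Y'_{I'J'})$ is a constant times $\delta_{II'}\delta_{JJ'}$.

\begin{prop}\label{haar}
If $u$ is a unitary letter with $\bar u=u$, its entries generate a copy of $L^\infty(O_N^+)$, with its Haar trace.
\end{prop}

\begin{proof}
There is a $*$-morphism mapping $o$ to $u$. Its composition with $\tau$ is translation invariant, so it is the Haar functional.
\end{proof}

The first example is $L^\infty(O_N^+)$ itself, with the letter $o$. Here is the second one.

\begin{defi}
$\PP$ is the von Neumann algebra generated by $*$-free circular variables of variance $1/N$, arranged as a letter $z$ and as matrices $x^{(1)},x^{(2)},\ldots$ of type $(0,2)$. Adding one more matrix $x$ of type $(0,2)$ gives an algebra denoted $\PP_x$.
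\end{defi}

Moments of circular variables are sums over non-crossing pairings, so the prescribed types do define a trace preserving coaction. We have $\PP\simeq L(\FF_\infty)$, see \cite{vdn}. The matrix $z$ is circular, so its polar part is a unitary letter.

\section{The defect}

We want to minimise the distance from a unitary letter to its conjugate.

\begin{defi}
For a unitary letter $U$ over $\PP$ we put
$$Z=U-\bar U,\qquad T=U^*Z,\qquad V=(T+T^*)/2.$$
The defect of $U$ is $\eta=\n Z$. Its local defects are the invariant elements
$$e=\tr(Z^*Z),\qquad E=e+\tr(TT^*)+\tr(UT^*TU^*).$$
\end{defi}

We have $Z^t=-Z^*$, and the following identities.
\begin{equation}\label{ids}
U^tU=1-T^*,\qquad UU^t=1-UZ^*,\qquad 2V=Z^*Z+1-\bar U^*\bar U
\end{equation}

Since $\tr(\bar U^*\bar U)=1$, we get $\tr V=e/2$ and $e\leq 4$. Also $\tr(ZZ^*)=e$ and $\tau(E)=3\eta^2$, and both $\tr(V^2)$ and $\tr(UV^2U^*)$ are at most $E$. The inequality $B\leq N^2\tr B$ for positive matrices gives
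\begin{equation}\label{opnorm}
\|V\|\leq\|Z\|\leq N\|e\|^{1/2}.
\end{equation}

We can exchange the two coactions, and replace $U$ by $U^*$. This replaces $Z,T,V$ by $Z^*,UT^*U^*,UVU^*$, and does not change $\eta,e,E$. Statements obtained in this way are called mirror statements.

On matrices over $L^2(\PP_x)$ we define two operators and a hermitian form.
$$\Theta A=-(UA)^tU,\qquad \VV A=VA+AV$$
$$Q(A)=\n{(1-\Theta)A}^2-\ip A{\VV A}$$

The operator $\Theta$ is unitary, and preserves the type $(0,2)$. We have $\overline{UA}=-U(\Theta A)^*$ and $(\Theta A)^*=\Theta^{-1}(A^*)$, so $Q(A^*)=Q(A)$. For $A$ bounded and self-adjoint, expanding the exponential and using $\bar Z=-Z$ gives
\begin{equation}\label{taylor}
\eta(Ue^{isA})^2=\eta^2+4s\re\ip T{iA}+s^2Q(A)+O(\|sA\|^3).
\end{equation}

\begin{defi}
$U$ is called $\theta$-stable if $\|T-V\|\leq\theta^2$, and
$$Q(A)\geq-\theta^2\n A^2$$
for any bounded $A$ of type $(0,2)$ over $\PP_x$.
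\end{defi}

\begin{prop}\label{var}
For any unitary letter $U_0$ and any $\theta>0$ there is a $\theta$-stable unitary letter $U$ with $\n{U-U_0}\leq 2\eta(U_0)/\theta$.
\end{prop}

\begin{proof}
We may assume $\eta(U_0)>0$. Unitary letters form a complete metric space for $\n\cdot$. We apply the Borwein-Preiss principle (\cite{bz}, Theorem 2.5.2) to $\eta^2$, with weights $\theta^22^{-i-1}$, $i\geq 0$. It gives unitary letters $U_i$, and a unitary letter $U$ with $\n{U-U_0}^2\leq 2\eta(U_0)^2/\theta^2$, such that $U$ minimises
$$\eta(Y)^2+\theta^2\sum 2^{-i-1}\n{Y-U_i}^2.$$

Up to a constant this function is $\eta(Y)^2-2\theta^2\re\ip BY$, where $B$ is a letter with $\|B\|\leq 1$.

Relabelling generators gives equivariant isomorphisms $\sigma_n:\PP_x\to\PP$ fixing $z,x^{(1)},\ldots,x^{(n)}$. Since $\sigma_n(B)\to B$, the letter $U$ is also a minimiser over $\PP_x$. We use now \eqref{taylor}. The first order condition says that $2T-\theta^2U^*B$ is self-adjoint. The second order condition gives the inequality for self-adjoint $A$, and the general case follows from $Q(A^*)=Q(A)$.
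\end{proof}

\section{Words}

We construct here substitutes for the corepresentations $o^k$, made from $U$. Let $\LL_k$ be the Hilbert space of tensors $w=p_kwp_k$ of type $(k,k)$, regarded as matrices on $X_k$.

\begin{defi}
For a letter $A$ and $w\in\LL_k$ the four blocks of $A\otimes w$ are denoted
\begin{align*}
A^+w&=p_{k+1}(A\otimes w)p_{k+1},& A^cw&=p_{k+1}(A\otimes w)\iota_k,\\
A^rw&=\iota_k^*(A\otimes w)p_{k+1},& A^-w&=\iota_k^*(A\otimes w)\iota_k.
\end{align*}
\end{defi}

The map $A^-:\LL_k\to\LL_{k-1}$ is the adjoint of $\bar A^+$. Computing the scalar product of $A\otimes w$ and $B\otimes w'$ blockwise gives
\begin{multline}\label{blocks}
\ip{A^+w}{B^+w'}+\ip{A^rw}{B^rw'}+\ip{A^cw}{B^cw'}\\
=\frac{Nd_k}{d_{k+1}}\ip w{\tr(A^*B)w'}-\frac{d_{k-1}}{d_{k+1}}\ip{A^-w}{B^-w'}.
\end{multline}

Unitarity of $U$ and of $\bar U^t$, together with Schur orthogonality, gives
\begin{equation}\label{unit}
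\n{U^+w}^2+\n{U^rw}^2=\n w^2=\n{\bar U^+w}^2+\n{\bar U^cw}^2.
\end{equation}

For $B$ of type $(0,2)$ we use the following two forms, where $q_+=p_{k+1}$ and $q_-=\iota_k\iota_k^*$.
$$\ip w{Bw'}_\pm=\frac1{d_{k\pm1}}\,\tau\Tr\big((1\otimes w)^*(B\otimes w')q_\pm\big)$$

These describe the compressions of $B$ to the plus and minus parts of $\CC^N\otimes L^2(\PP)$, for the column coaction. They satisfy
\begin{equation}\label{pm}
d_{k+1}\ip w{Bw'}_++d_{k-1}\ip w{Bw'}_-=Nd_k\ip w{\tr(B)w'}.
\end{equation}

The off-diagonal blocks vanish when $A=o$ and $w=o^k$. In general they come with a factor $1/N$, which is the reason for taking $N$ large.

\begin{lemm}\label{cap}
There are linear maps $\Phi,\Psi$ of norm at most $C/N$, depending only on $N$ and $k$, such that $\Phi(1\otimes w)=0$ and
$$A^rB^+w=\Phi(A^tB\otimes w)+\Psi(A\otimes B^rw)$$
for $w\in\LL_k$. The same holds with $c$ in place of $r$, and $AB^t$ in place of $A^tB$. Moreover
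$$\n{A^-B^+w}\leq C\n{A^tB\otimes w}+C\n{A\otimes B^rw}.$$
\end{lemm}

\begin{proof}
We have $B^+w=(B\otimes w)p_{k+1}-\iota_kB^rw$. Thus $\iota_{k+1}^*(A\otimes B^+w)$ is $\sqrt{d_k/d_{k+1}}$ times
$$(\cap\otimes1)(A\otimes B\otimes w)(1\otimes p_{k+1})-(\cap\otimes1)(1\otimes\iota_k)(A\otimes B^rw).$$

The entries of $\cap(A\otimes B)$ are those of $A^tB$. By \eqref{iota}, the unnormalised Hilbert-Schmidt norms of the two resulting terms are at most $C\sqrt{d_k}\,\n{A^tB\otimes w}$ and $C\sqrt{d_k}\,\n{A\otimes B^rw}$.

Multiplying on the right by $\iota_{k+1}$ gives the last assertion. Multiplying by $p_{k+2}$ and normalising by $d_{k+2}$ gives the first one, with $\Phi(1\otimes w)=0$ because $(\cap\otimes 1)p_{k+2}=0$. The column version follows by transposition.
\end{proof}

\begin{defi}
The words associated to $U$ are
$$W_k=(U^+)^k1=p_kU^{\otimes k}p_k,\qquad \wt W_k=(\bar U^+)^k1.$$
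\end{defi}

The mirror of $W_k$ is $\wt W_k^t$. Fix an invariant element $y\in\PP$ with $\n y=1$, and put
$$w_k=W_ky,\qquad e_k=\ip{w_k}{ew_k},\qquad E_k=\sum_{j\leq k}2^{j-k}\ip{w_j}{Ew_j}.$$

We define $\wt w_k,\wt e_k,\wt E_k$ in the same way from $\wt W_k$. By \eqref{unit} the norms of $w_k$ and $\wt w_k$ are non-increasing.

\begin{prop}\label{words}
We have the following estimates.

(i) $\n{U^rw_k}^2+\n{U^cw_k}^2+\n{Z^rw_k}^2\leq CN^{-2}E_k$ and $\n{Z^-w_k}^2\leq CE_k$.

(ii) $\ip{w_k}{Vw_k}_+\geq e_k/4-CE_k/N$.

(iii) $\ip{\wt w_{k+1}}{V\wt w_{k+1}}_-\geq\wt e_k/4-C\wt E_k/N$.

(iv) $\n{w_k-\wt w_k}\leq 2k\|e\|^{1/2}$.
\end{prop}

\begin{proof}
(i) Lemma \ref{cap} and \eqref{ids} give
$$\n{U^rw_{k+1}}^2\leq CN^{-2}\big(\ip{w_k}{Ew_k}+\n{U^rw_k}^2\big)$$
and the same for $U^c$, so the first two bounds follow by induction. The other two follow from the same lemma, because $Z^tU=-T^*$ and $e\leq 4$.

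(ii) With $w=w_k$, formulae \eqref{ids} and \eqref{unit} give
$$2\ip w{Vw}_+=\n{Z^+w}^2+\n{Z^rw}^2+\n{\bar U^cw}^2-\n{\bar U^rw}^2.$$

We have $\n{\bar U^cw}^2\geq\frac12\n{Z^cw}^2-\n{U^cw}^2$ and $\bar U^r=U^r-Z^r$. We conclude by (i), and by \eqref{blocks} with $A=B=Z$.

(iii) The left term equals $\ip{\wt w_{k+1}^t}{(V\otimes1)\wt w_{k+1}^t}$, normalised by $d_{k+1}$, and we have
$$\wt w_{k+1}^t=(U^*\otimes\wt w_k^t)p_{k+1}-\iota_k(\bar U^c\wt w_k)^t.$$

The first summand contributes the quantity in the mirror of (ii). By \eqref{pm}, its product with $V$ has squared norm at most $2\wt E_k$. The second summand has squared norm at most $CN^{-2}\wt E_k$, by the mirror of (i). Since $\|V\|\leq 2N$, all remaining terms are bounded by $C\wt E_k/N$.

(iv) We have $w_{k+1}-\wt w_{k+1}=Z^+w_k+\bar U^+(w_k-\wt w_k)$, and $\bar U^+$ is a contraction.
\end{proof}

For $y=1$ more can be said. Since $W_k$ and $\wt W_k^t$ are contractions, the densities $d_k^{-1}\Tr(W_kW_k^*)$ and $d_k^{-1}\Tr(\wt W_k\wt W_k^*)$ are at most $1$. In particular $E_k,\wt E_k\leq 6\eta^2$. By \eqref{unit} and (i), these densities have trace at least $1-Ck\eta^2/N^2$. Thus for any positive $b\in\PP$ we have
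\begin{equation}\label{density}
\tau(b)-C\|b\|k\eta^2/N^2\leq\ip{W_k}{bW_k}\leq\tau(b),
\end{equation}
and the same for $\wt W_k$.

\section{Waves}

We construct now almost fixed vectors for $\Theta$. They are linear in the free matrix $x$.

Let $H=L^2(\PP)$, and let $\KK\subset L^2(\PP_x)$ be the closed span of the spaces $\PP x_{ab}\PP$. By freeness we have
$$M_N(\KK)=(\CC^N\otimes H)\otimes\CC^{N^2}\otimes\overline{(\CC^N\otimes H)}.$$

The outer factors are called left and right legs. We denote by $L^\pm$ and $R^\pm$ the projections onto their plus and minus parts, for the column coaction. We define $\wt L^\pm$ by multiplying on the left by $U$, projecting the left leg for the row coaction, and multiplying back. We define $\wt R^\pm$ similarly, using right multiplication by $U^*$.

The row spin of the left copy of $H$ is called level. It is preserved by these projections and by $\VV$, and $\Theta$ changes it by at most $1$. Thus a sum of vectors, the $k$-th of which has levels within $\ell$ of $k$, has squared norm at most $2\ell+1$ times the sum of squared norms. We use this without further mention.

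The middle factor has row spin $0$, and column spins $0,2$. So the fusion rules give the following balance rule. In a tensor of type $(0,2)$ or $(1,1)$ over $\KK$, the two legs, each taken with its external index, have equal row spins, and column spins differing by at most $2$. Applied to $UA$ and to its transpose, this gives
\begin{equation}\label{balance}
\Theta\wt L^\pm A=\wt R^\mp\Theta A
\end{equation}
for any $A$ of type $(0,2)$.

Let $S$ be a matrix on $\CC^N\otimes X_k$, with entries in the span of the $x_{ab}$. For $K,K'\in\LL_k$ we put
$$S[K,K']_{ab}=\sum_{I,J,J'}K_{IJ}\,S_{aJ,bJ'}\,(K'_{IJ'})^*.$$

By Schur orthogonality its norm is $\n S\n K\n{K'}$, and if $S=q_\pm S$ then
\begin{equation}\label{pot}
\ip{S[K,K']}{B\,S[K,K']}=\n S^2\,\n{K'}^2\,\ip K{BK}_\pm
\end{equation}
for $B$ of type $(0,2)$. There is a similar formula on the right. If $S$ is obtained from $1\otimes x$ by Temperley-Lieb maps, then $S[K,K']$ has type $(0,2)$.

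\begin{defi}
Let $t_0=0$, $t_1=x-\tr x$ and $t_k=p_k(1\otimes t_1)p_k$. We put $O_0=t_1$ and, for $k\geq1$,
$$O_k=-d_k\,p_{k+1}(1\otimes t_k)\iota_k\iota_k^*,\qquad D_k=\frac N{d_{k-1}}\,\iota_kt_{k-1}\iota_k^*.$$
\end{defi}

These matrices come from the exact case, where $\PP$ is replaced by $L^\infty(O_N^+)$ and $U=o$. There we write $[S]$ for $S[o^k,o^k]$.

\begin{lemm}\label{model}
In the exact case we have
$$\Theta[O_k]=[O_{k+1}]+[D_{k+1}].$$
Also $D_1=0$ and $\n{D_k}\leq(2/N)^{k-1}$, and the numbers $\n{O_k}$ are non-increasing, and lie between $1-CN^{-2}$ and $1$.
\end{lemm}

\begin{proof}
The partial trace formula for $p_k$ gives
$$N\,\tau\Tr(t_k^*t_k)=\frac{d_k^2}{d_{k-1}}-\frac{d_k}N=\frac{d_kd_{k+1}}{Nd_{k-1}}.$$

Thus $\n{D_k}^2=(Nd_{k-1}d_{k-2})^{-1}$ for $k\geq2$. For such $k$ the space $X_2$ occurs once in $X_{k-1}\otimes X_{k-1}$, so $\iota_k^*(1\otimes t_k)\iota_k=\lambda_kt_{k-1}$ for some scalar $\lambda_k$. The left term is $d_{k-1}/d_k$ times the partial trace of $t_k$ over its first leg. Pairing with $1\otimes t_1$ we get
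$$\lambda_k=\frac{d_{k+1}d_{k-2}}{d_kd_{k-1}}=1-\frac N{d_kd_{k-1}}.$$

For $k=1$ the left term vanishes. Consider now $\gamma_k=\Tr(o^kt_k(o^k)^*)$. We have $\gamma_k1=[1\otimes t_k]$, and the decomposition of $o\otimes o^k$ gives
$$d_k\,o^*\gamma_ko=d_{k+1}[\iota_{k+1}t_k\iota_{k+1}^*]+d_{k-1}[t_k].$$

Each matrix $o^*\gamma_jo-\gamma_j1$ is fixed by $\Theta$. In the sum of these matrices with coefficients $d_j$, taken up to a large $j$, the part of level $k$ is
$$d_k[t_{k+1}+\iota_kt_{k-1}\iota_k^*-1\otimes t_k].$$

Its projection by $L^+$ is $[O_k]$, and for $k\geq1$ its projection by $R^-$ is $[O_k]+[D_k]$. In the exact case $\Theta$ maps the matrices $[S]$ of level $k$ in $L^\pm$ to matrices of level $k\pm1$ in $R^\mp$. This gives the formula. Finally $\n{O_0}^2=1-N^{-2}$, and unitarity gives $\n{O_k}^2=\n{O_{k+1}}^2+\n{D_{k+1}}^2$.
\end{proof}

We return to $\PP$. Consider the following sesquilinear map.
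$$\chi_k(Y,K')_{bi}=-\sum Y_{iI,aJ}\,(O_k)_{aJ,bJ'}\,(K'_{IJ'})^*$$

\begin{prop}\label{step}
For letters $A,B$, and $K,K'\in\LL_k$, $K''\in\LL_{k+1}$, we have
\begin{align*}
-(A\,O_k[K,K'])^t&=\chi_k(A^+K,K')+\beta_k(A^rK,K'),\\
\chi_k(K'',K')\bar B&=(O_{k+1}+D_{k+1})[K'',B^+K']+\beta_k'(K'',B^cK'),
\end{align*}
where $\chi_k,\beta_k,\beta_k'$ are sesquilinear maps of norm at most $1$.
\end{prop}

\begin{proof}
The first left term is $\chi_k((A\otimes K)p_{k+1},K')$, and we have $(A\otimes K)p_{k+1}=A^+K+\iota_kA^rK$. The second left term has $(b,b')$ entry
$$-\sum K''_{iI,aJ}\,(O_k)_{aJ,bJ'}\,\big((B\otimes K')_{iI,b'J'}\big)^*.$$

Here $B\otimes K'$ can be replaced by $p_{k+1}(B\otimes K')=B^+K'+(B^cK')\iota_k^*$. The first summand gives $S[K'',B^+K']$, with $S$ independent of the algebra and of the tensors. The map $S\to[S]$ being injective, Lemma \ref{model} identifies $S$. By Schur orthogonality each of the three maps multiplies the norms of its arguments by $\n{O_k}$.
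\end{proof}

Put $\psi_k=O_k[W_k,\wt W_k]$. With $A=U$ and $B=\bar U$ we get
\begin{equation}\label{shift}
\n{\Theta\psi_k-\psi_{k+1}}+\n{\psi_{k+1}-\chi_k(W_{k+1},\wt W_k)U}\leq C\eta/N+2\n{D_{k+1}}.
\end{equation}

\begin{defi}
The wave of length $L\geq N$ is
$$\xi=\sum f_k\psi_k$$
where $f_k$ is proportional to $\max(0,L-|k-2L|)$, and $\sum f_k^2=1$.
\end{defi}

We have $\n\xi\leq1$ and $\xi=L^+R^-\xi$. The matrices $D_k$ involved have norm at most $L^{-2}$.

\begin{prop}\label{wave}
The wave has the following properties.

(i) $\n{(1-\Theta)\xi}\leq C/L+C\eta/N$.

(ii) $Q(\xi)\leq C/L^2+C\eta^2/N-\frac18\sum f_k^2\n{\wt W_k}^2\ip{W_k}{eW_k}$.

(iii) $\ip\xi{B\xi}\leq2\tau(B)$ and $\ip\xi{\xi B}\leq2\tau(B)$, for $B\geq0$ of type $(0,2)$ over $\PP$.

(iv) $\n{\xi-\sum f_k\Theta^kx}\leq C\sqrt L\,(1+L\eta)/N$.
\end{prop}

\begin{proof}
Assertion (i) follows from \eqref{shift}, and (ii) follows from (i), \eqref{pot} and Proposition \ref{words}.

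The first bound in (iii) follows from \eqref{pm} and \eqref{density}. For the second one, $\wt W_k^t$ is a contraction on $X_k$, so
$$\ip{\wt W_k}{B\wt W_k}_-\leq d_k^{-1}\tau\Tr((B\otimes1)p_k)=\tau(B).$$

Finally $\n{x-\psi_0}=1/N$, so \eqref{shift} gives $\n{\Theta^kx-\psi_k}\leq C(1+k\eta)/N$. Together with $\sum f_k\leq C\sqrt L$ this gives (iv).
\end{proof}

\section{Local bounds}

The defect of a stable letter cannot concentrate on a small projection. To see this we test stability on a two-sided wave, passing through that projection.

\begin{theo}\label{local}
If $U$ is $\theta$-stable and $\theta\leq1$, then $\|E\|\leq C\theta$.
\end{theo}

\begin{proof}
From $\|T-T^*\|\leq2\theta^2$ we get $E\leq5e+16\theta^4$. Let $y$ be as in section 3, let $L=\lceil1/\theta\rceil$, and put
$$a_k=O_k[w_k,\wt W_k],\qquad b_k=O_k'[W_k,\wt w_k]^*,\qquad c_k=D_k[\wt w_k,\wt W_k].$$

Here $O_k'$ is $O_k$ with $x^*$ in place of $x$, so that $a_0=b_0$. With $g_k=\max(0,1-k/L)$, our test vector is
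$$A=a_0+\sum_{k\geq1}g_k(a_k+b_k+c_k).$$

Proposition \ref{step} and its adjoint give
$$\Theta a_k=a_{k+1}+c_{k+1}+r_k,\qquad\Theta(b_{k+1}+c_{k+1})=b_k+r_k'.$$

By Proposition \ref{words} (i), (iv), the first error satisfies
$$\n{r_k}^2\leq CN^{-2}\big(E_k\n{\wt W_k}^2+\wt E_k^1\n{w_{k+1}}^2\big)+C(k+1)^2\n{D_{k+1}}^2\|e\|,$$
where the exponent $1$ refers to the choice $y=1$. The second one satisfies the same bound, with the roles of $y$ and $1$ exchanged. Summation by parts gives
$$\n{(1-\Theta)A}^2\leq C/L+C\sum\big(g_k^2\n{r_k}^2+g_{k+1}^2\n{r_k'}^2\big).$$

The operator $\VV$ preserves the level and the column spins of both legs. These data distinguish the summands of $A$, so $\ip A{\VV A}$ has no cross terms. We bound it from below by \eqref{pot} and Proposition \ref{words} (ii), (iii). The $c_k$ contribute at least $-CN^{-2}\|E\|$.

The other terms form four families, given by the two legs of the $a_k$ and of the $b_k$. Consider the left legs of the $a_k$, with weights $\omega_k=g_k^2\n{\wt W_k}^2$. Together with the corresponding part of the errors, they contribute to $Q(A)$ at most
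$$\sum\omega_k\big(CE_k/N-e_k/8\big).$$

The weights are non-increasing, so $\sum\omega_kE_k\leq10\sum\omega_ke_k+CL\theta^4$. Thus this contribution is at most $CL\theta^4-e_0/16$.

The other three families have non-increasing weights as well. The only difference concerns the right legs of the $a_{k+1}$, where the gain has weight $g_{k+1}^2$ and the error has weight $g_k^2$. Since $g_k^2\leq2g_{k+1}^2+2/L^2$ and $\|E\|\leq C$, this costs at most $C/L$. So these families contribute at most $CL\theta^4+C/L$.

Since $\n A^2\leq CL$, stability gives
$$\tau(y^*ey)=e_0\leq C\theta+CN^{-2}\|E\|.$$

We take for $y$ normalised spectral projections of $e$ near the top of its spectrum. This bounds $\|e\|$ by the right term, and the result follows.
\end{proof}

From now on, until the end of next section, $U$ is $\theta$-stable with $\theta\leq N^{-7/4}$, and $\xi$ is the wave of length $L=\lceil1/\theta\rceil$.

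\begin{coro}\label{cs}
We have $\eta\leq C\theta$, and
$$|\ip A{\VV\xi}|\leq C\theta\big(\n{(1-\Theta)A}+\theta\n A+|\ip A{\VV A}|^{1/2}\big)$$
for any bounded $A$ of type $(0,2)$ over $\PP_x$.
\end{coro}

\begin{proof}
We have $L\eta^2\leq L\|e\|\leq C$. So for $k\leq4L$ formula \eqref{density} gives
\begin{equation}\label{mass}
\n{W_k}^2,\ \n{\wt W_k}^2\geq1-CN^{-2},\qquad\ip{W_k}{eW_k}\geq\eta^2/2.
\end{equation}

Stability and Proposition \ref{wave} (ii) give now $\eta\leq C\theta$ and $Q(\xi)\leq C\theta^2$. Also $\n{(1-\Theta)\xi}\leq C\theta$. The second assertion is then the Cauchy-Schwarz inequality for the positive form $Q+\theta^2\n\cdot^2$.
\end{proof}

\section{Scattering}

The bound $\eta\leq C\theta$ is not enough for iterating Proposition \ref{var}, and we need to gain a power of $\theta$. We show that the translates of $\VV\xi$ by $\Theta$ add up like orthogonal vectors. For an integer $\ell$ we use the following operator.
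$$\Sigma=1+\Theta+\ldots+\Theta^{\ell-1}$$

There are two cases, according to whether $V$ is known to be small in operator norm or not.

\begin{prop}\label{small}
If $\theta\leq N^{-5}$ then $\eta\leq C\theta^{1+1/24}$.
\end{prop}

\begin{proof}
Put $\rho=\theta^{1/4}$ and $\ell=\lfloor\theta^{-1/12}\rfloor$, so that $\ell^3\rho\leq1$. By \eqref{opnorm} we have $\|Z\|\leq\rho$. Corollary \ref{cs} with $A=\Sigma^*\Sigma\VV\xi$ gives $\n{\Sigma\VV\xi}\leq C\theta$.

For $s$ real let $U_s=U+sZ$ and $\Theta_sA=-(U_sA)^tU_s$. The derivative of $\Theta_sA$ at $0$ is $\Theta(TA)+(\Theta A)T$. Since $\n{(1-\Theta)\xi}$ and $\n{V\xi}$ are at most $C\theta$, the derivative of $\Theta_s^\ell\xi$ differs from $\Sigma\VV\xi$ by at most $C\theta+C\ell^2\rho\theta$. Thus
\begin{equation}\label{upper}
\Big\|\frac d{ds}\Big|_{s=0}\Theta_s^\ell\xi\Big\|_2\leq C\theta.
\end{equation}

We bound this derivative from below, in three steps.

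(1) We claim that the numbers $a_j=\sup_k\n{(U^{+*})^jZ^+W_k}$ satisfy
\begin{equation}\label{decay}
a_j\leq(C/N)^j\eta+C\rho\theta\qquad(j\geq1).
\end{equation}

The four blocks of $Z$ are operators of norm at most $C\rho$. By Lemma \ref{cap} and Proposition \ref{words}, the vectors $Z^\pm W_k$ have norm at most $C\eta$, and $Z^rW_k$, $Z^cW_k$, $U^rW_k$, $U^cW_k$ have norm at most $C\eta/N$. For a unit vector $w$ the same lemma gives
$$\n{U^r(U^+)^jw}+\n{U^c(U^+)^jw}\leq C(C/N)^j+C\rho.$$

Also $\n{U^-U^+w-w}\leq\n{Z^+w}+\n{\bar U^cw}$ by \eqref{unit}. Since $\tr T$ is within $\theta^2$ of $e/2$, both $\tr(T)W_k$ and $\tr(T^*)W_k$ have norm at most $C\rho\theta$.

Let $b_j=\sup_k\n{(U^{+*})^jZ^-W_k}$, and recall that $Z^-=-Z^{+*}$. We apply \eqref{blocks} to $\ip{U^+(U^+)^{j-1}w}{Z^+W_k}$ and to $\ip{Z^+(U^+)^jw}{U^+W_k}$. With the above estimates we get $a_1\leq C\eta/N+C\rho\theta$, and
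\begin{align*}
a_j&\leq CN^{-2}b_{j-2}+(C/N)^j\eta+C\rho\theta&&(j\geq2),\\
b_j&\leq CN^{-2}a_j+C\rho\theta&&(j\geq0).
\end{align*}

Together with $a_0\leq C\eta$, this proves \eqref{decay}.

(2) Fix $L\leq k\leq3L$. For $j\leq\ell$ let $Y_j$ be the derivative of $(U_s^+)^jW_k$ at $0$. We have
$$Y_0=0,\qquad Y_{j+1}=U^+Y_j+Z^+W_{k+j},$$
so $\n{Y_j}\leq C\ell\eta$. Let $\lambda_j=\n{U^rY_j+Z^rW_{k+j}}$, which is the norm of the derivative of $U_s^r(U_s^+)^jW_k$. The derivative of $U_s^tU_s$ is $T-T^*-Z^*Z$, whose $2$-norm is at most $C\rho\theta$. So differentiating the formula in Lemma \ref{cap} gives
$$\lambda_{j+1}\leq CN^{-1}(\lambda_j+\ell\rho\theta).$$

Since $\lambda_0\leq C\eta/N$, we obtain
\begin{equation}\label{lambda}
\lambda_j\leq C2^{-j}\eta/N+C\ell\rho\theta.
\end{equation}

In particular $\n{U^rY_j}\leq C\eta/N+C\ell\rho\theta$. By \eqref{blocks} and \eqref{mass} we have $\n{Z^+W_{k+j}}^2\geq\eta^2/3$. Now \eqref{unit} and \eqref{decay} give
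\begin{align*}
\n{Y_{j+1}}^2&\geq\n{Y_j}^2+\eta^2/4-C\ell^2\rho\theta^2,\\
|\ip{Y_{j+1}}{W_{k+j+1}}|&\leq|\ip{Y_j}{W_{k+j}}|+C\rho\theta.
\end{align*}

In the second line we have used $W_{k+j+1}=(U^+)^{k+j+1}1$. Thus the component of $Y_\ell$ orthogonal to $W_{k+\ell}$ has norm at least $\sqrt\ell\,\eta/2-C\theta$.

(3) We apply Proposition \ref{step} $\ell$ times, with $A=U_s$ and $B=\bar U_s$.
$$\Theta_s^\ell\psi_k=O_{k+\ell}[(U_s^+)^\ell W_k,(\bar U_s^+)^\ell\wt W_k]+\sum_{j<\ell}\Theta_s^{\ell-1-j}r_j(s)$$

Here $r_j(s)$ collects the terms $\beta,\beta',D$. We have $\n{r_j(0)}\leq C\theta$, and by \eqref{lambda} and its mirror the derivative of $r_j$ at $0$ has norm at most $C2^{-j}\eta/N+C\ell\rho\theta$. So the derivative of the sum has norm at most $C\eta/N+C\ell^2\rho\theta$, and its levels are within $\ell$ of $k$.

The derivative of the first term has level $k+\ell$, and by (2) its norm is at least $\sqrt\ell\,\eta/4-C\theta$. Summing over $k$ with coefficients $f_k$, we find that the left term in \eqref{upper} is at least
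$$\sqrt\ell\,\eta/4-C\theta-C\sqrt\ell\,(\eta/N+\ell^2\rho\theta).$$

Thus $\sqrt\ell\,\eta\leq C\theta$, as claimed.
\end{proof}

This is enough for the embedding. The entropy bound needs larger values of $\theta$, and for these we use the fact that plus parts persist under $\Theta$. Put
$$\gamma(A)=\n{\tr A}+\n{\tr(UAU^*)}.$$

\begin{lemm}\label{persist}
For $A\in M_N(\KK)$ we have $|\gamma(\Theta A)-\gamma(A)|\leq2\|e\|^{1/2}\n A$, and
$$\n{\Pi\,\Theta^\varepsilon A}\leq(1+C/N)\n{\Pi A}+2\gamma(A)$$
when $(\Pi,\varepsilon)$ is one of $(L^-,1)$, $(\wt R^-,1)$, $(R^-,-1)$, $(\wt L^-,-1)$. Also $\n{\tr A}\leq2\n A/N$ on the ranges of $L^-,R^-$, and $\n{\tr(UAU^*)}\leq2\n A/N$ on those of $\wt L^-,\wt R^-$.
\end{lemm}

\begin{proof}
We have $\tr(\Theta A)=-\tr(UAU^t)$ and $\tr(U(\Theta A)U^*)=-\tr(U^tUA)$. Together with $U^t=U^*-Z^*$ this gives the first assertion. For the other ones, by taking adjoints and mirrors it is enough to consider $L^-$.

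Place the second index of $A$ to the left of the first one. Then $A$ is a vector in a multiple of $\CC^N\otimes\CC^N\otimes H$, and $\Tr$ is $\cap\otimes1$. The bound on $\tr(L^-A)$ follows from \eqref{iota}.

Let $\pi$ be the column corepresentation on $H$. Since $U$ intertwines $o\otimes\pi$ with a multiple of $\pi$, the operator $\Theta^{-1}L^-\Theta$ is the projection onto the minus part of $\CC^N\otimes(\CC^N\otimes H)$. On a summand $\CC^N\otimes X_{n+1}$ of the range of $L^+$ it equals $\iota_{n+1}\iota_{n+1}^*$. Thus
$$\n{L^-\Theta L^+A}\leq2\n{\tr(L^+A)}\leq2\n{\tr A}+4\n{L^-A}/N,$$
and the result follows.
\end{proof}

The proof shows as well that $\Theta^{-1}L^\pm\Theta$ commutes with left multiplication by matrices of type $(0,2)$ over $\PP$.

\begin{prop}\label{large}
If $\theta\leq N^{-7/4}$ then $\eta\leq C\theta N^{-1/160}$.
\end{prop}

\begin{proof}
Put $\delta=N^{-1/4}$ and $\ell=\lfloor N^{1/40}\rfloor$. We have $\|E\|\leq CN^{-7/4}$ and $\|V\|\leq CN^{1/8}$. Let $S=V1_{[-\delta,\delta]}(V)$, so that $|V-S|\leq V^2/\delta$. We write $\approx$ for equality up to $C\delta\theta$ in $2$-norm.

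(1) The truncation $S$ carries a fixed part of the defect. For any $B\in M_N(\PP)$ we have
$$\|\bar B\|\leq N\,\|\tr|B|\,\|^{1/2}\,\|\tr|B^*|\,\|^{1/2}.$$

This follows from the Cauchy-Schwarz inequality, after writing $B=B_1B_2$ with $B_1B_1^*=|B^*|$ and $B_2^*B_2=|B|$. For $B=U(V-S)$ we get
$$|\ip B{\bar B}|\leq\|\bar B\|\,\tau(|B|)\leq N\|E\|\delta^{-2}\n B^2\leq\n B^2/2.$$

Thus $\n B\leq\n{B+\bar B}$. Since $Z+\bar Z=0$ and $\|Z-UV\|\leq\theta^2$, this gives
\begin{equation}\label{trunc}
\eta\leq3\n S+3\theta^2.
\end{equation}

(2) Let $F$ be $S$ or $V$. Then $\n F\leq C\theta$ and $\n{\tr F}\leq C\n E/\delta\leq C\delta\theta$. Using \eqref{pm} for $F$ and for $F^2$ we get, for unit vectors $w\in\LL_k$,
$$|\ip w{FW_k}_+|\leq2\n{\tr F}+CN^{-2}\ip{W_k}{F^2W_k}_-^{1/2}\leq C\delta\theta.$$

Lemma \ref{cap} gives $\n{(UF)^rW_k}\leq C\theta/N$. These two bounds mean that
\begin{equation}\label{left}
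L^+(F\xi)\approx0,\qquad\wt L^+(F\xi)\approx0.
\end{equation}

By \eqref{shift}, $\xi$ is within $C\theta/N$ of $\sum f_{k+1}\chi_k(W_{k+1},\wt W_k)U$, which is in the range of $\wt R^+$. The mirror bounds apply to its right leg, and give
\begin{equation}\label{right}
\wt R^+(\xi V)\approx0,\qquad R^+(\xi V)\approx0.
\end{equation}

All vectors $F\xi,\xi V$ have norm at most $C\theta$. Lemma \ref{cap}, applied to $(US)^-$ and $(US)^c$, gives $\ip{W_k}{S^2W_k}_-\leq C\theta^2$. So by \eqref{pm} and \eqref{density} we have
\begin{equation}\label{lower}
\n{S\xi}^2\geq\n S^2/2-C\theta^2/N^2.
\end{equation}

(3) Put $v=S\xi$ and $v_j=\Theta^jv$. We claim that for $|j|\leq\ell$ each of the following vectors has norm at most $C\ell\delta\theta$.
\begin{equation}\label{sectors}
\begin{aligned}
&L^-v_j\quad(j\geq1),&\qquad&\wt R^-v_j\quad(j\geq0),\\
&R^-v_j\quad(j\leq-1),&&\wt L^-v_j\quad(j\leq-2).
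\end{aligned}
\end{equation}

We have $v=R^-v\approx\wt L^-v$, so Lemma \ref{persist} gives $\gamma(v_j)\leq C\delta\theta$. By the same lemma, it is enough to show that the first vector in each family is $\approx0$.

Both $\Theta^{-1}L^-\Theta$ and $\wt R^-$ commute with $S$, and map $\xi$ to vectors of norm at most $C\theta$. Since $\|S\|\leq\delta$, this settles the first two families.

For the third one we have $v_{-1}=-U^*(vU^*)^t$, and by \eqref{left} we may replace $v$ by $L^-v$. In $(L^-S\psi_k)U^*$ the two copies of $H$ have column spins $k+2$ and $k-1$. After transposition the column index belongs to the right leg, which by the balance rule has spin $k$. Thus $R^-v_{-1}\approx0$.

For the fourth one, \eqref{shift} shows that up to $\approx$ the right copy of $H$ in $\Theta^{-1}S\psi_k$ is spanned by entries of $\wt W_{k-1}$. Since $\n{U^r\wt W_{k-1}}\leq C\eta$, we get $\wt R^+R^+v_{-1}\approx0$, hence $\wt R^+v_{-1}\approx0$. Now \eqref{balance} gives $\wt L^-v_{-2}\approx0$.

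(4) We claim that for $|j|\leq\ell$ we have
\begin{equation}\label{harmless}
\n{\VV v_j}\leq C\ell N^{-1/8}\theta.
\end{equation}

By Lemma \ref{plus}, left multiplication by $V$ has norm at most $2\|E\|^{1/2}$ on the ranges of $L^+,\wt L^+$, and the same holds for right multiplication and $R^+,\wt R^+$. Together with \eqref{sectors} this bounds all terms, except for $Vv_0$ and $Vv_{-1}$. The first one is $S^2\xi\approx0$.

For the second one put $\xi'=\Theta^{-1}L^+\Theta\xi$. Then $\n{\xi U^*+(U\xi')^t}\leq C\theta$, so
$$v_{-1}\approx U_1^*S_2U_1\xi',$$
where subscripts show on which index a matrix acts, always by left multiplication. The vector $U_1\xi'$ is in the plus part for the second index. So Lemma \ref{plus} and Proposition \ref{wave} (iii) give
$$\n{V_1U_1^*S_2U_1\xi'}^2\leq2\ip{\xi'}{B\xi'}\leq2\ip\xi{B\xi}\leq4\tau(B),$$
where $B=U_1^*\tr_2(S_2U_1V_1^2U_1^*S_2)U_1$ is positive, of type $(0,2)$. We have $\tau(B)\leq\delta^2\eta^2$, and \eqref{harmless} follows.

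(5) We apply Corollary \ref{cs} to the following vector.
$$A=\Sigma^*\Sigma v=\sum_{|j|<\ell}(\ell-|j|)v_j$$

We have $R^+v=R^+(V\xi)=0$. So \eqref{left}, \eqref{right}, \eqref{sectors} show that $\ip{v_j}{\xi V}$ for all $j$, and $\ip{v_j}{V\xi}$, $\ip{v_j}v$ for $j\neq0$, are bounded by $C\ell\delta\theta^2$. Together with \eqref{harmless} and $\ell^5\leq N^{1/8}$, this gives
$$|\ip A{\VV\xi}|\geq\ell\n{S\xi}^2-C\theta^2,$$
$$\n{(1-\Theta)A}^2\leq C\ell\theta^2,\qquad|\ip A{\VV A}|\leq C\theta^2.$$

Also $\n A\leq C\ell^2\theta\leq C$. Thus $\n{S\xi}^2\leq C\theta^2/\sqrt\ell$, and we conclude by \eqref{trunc} and \eqref{lower}.
\end{proof}

\section{Embedding results}

We can now correct approximate solutions into exact ones.

\begin{theo}\label{stab}
If $U$ is a unitary letter over $\PP$ of defect $\eta\leq N^{-16/9}$, there is a unitary letter $u=\bar u$ over $\PP$ such that
$$\n{u-U}\leq C\eta^{1/2000}.$$
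\end{theo}

\begin{proof}
Let $\kappa=1/1000$. A $\theta$-stable letter with $\theta\leq N^{-7/4}$ has defect at most $C\theta^{1+\kappa}$. This follows from Proposition \ref{small} if $\theta\leq N^{-5}$, and from Proposition \ref{large} otherwise.

If $\eta>0$ we apply Proposition \ref{var} with $\theta=\eta^{1-\kappa/2}\leq N^{-7/4}$. We get a unitary letter within $2\eta^{\kappa/2}$ of $U$, whose defect is at most $\eta/2$. Iterating gives a Cauchy sequence, and $u$ is its limit.
\end{proof}

\begin{theo}\label{emb}
For $N$ large there are trace preserving embeddings
$$L^\infty(O_N^+)\subset L(\FF_\infty),\qquad L^\infty(S_{N^2}^+)\subset L(\FF_\infty).$$
\end{theo}

\begin{proof}
Unitary letters over $\PP$ exist. By Proposition \ref{var} and Theorem \ref{local} their defects can be arbitrarily small. Theorem \ref{stab} and Proposition \ref{haar} give the first embedding.

By \cite{behy}, the algebra of $S_{N^2}^+$ has a trace preserving embedding into matrices over that of the quantum automorphism group of $M_N(\CC)$. The latter is the even part of the algebra of $O_N^+$ (\cite{ba2}). Since $M_d(L(\FF_\infty))\simeq L(\FF_\infty)$, we get the second embedding.
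\end{proof}

\section{Entropy}

Let $u=\bar u$ be a unitary letter, and $\mathcal O$ a neighbourhood of the joint law of its entries. A microstate of size $m$ is an $N\times N$ matrix of self-adjoint $m\times m$ matrices of norm at most $2$, with law in $\mathcal O$. Let $K_\varepsilon(\mathcal O,m)$ be the least cardinality of a set of microstates which is $\varepsilon$-dense for $\n\cdot$, up to simultaneous conjugation by the unitary group $U(m)$. The $1$-bounded entropy is
$$h=\sup_{\varepsilon>0}\,\inf_{\mathcal O}\,\limsup_{m\to\infty}\frac1{m^2}\log K_\varepsilon(\mathcal O,m).$$

By \cite{ha1} it depends only on the tracial von Neumann algebra generated, and $h<\infty$ if this algebra is strongly $1$-bounded.

We bound $h$ from below by a martingale form of Sudakov's argument. For this we need an exact solution which is correlated with a noise.

Let $L=\lceil N^{9/5}\rceil$. Let $0<s\leq1/4$, let $n$ be an integer, and put $t=s/n$. We add to $\PP$ free matrices $x_0,\ldots,x_{n-1}$ of type $(0,2)$, which gives an isomorphic algebra with coaction. Starting from a unitary letter $U_0=\bar U_0$ over $\PP$, we define
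\begin{equation}\label{walk}
U_{j+1}=U_j\exp\big(i\sqrt t\,(\xi_j+\xi_j^*)\big),\qquad X=i\sqrt t\,\sum_{j<n}U_j\sum_kf_k\Theta_j^kx_j.
\end{equation}

Here $\Theta_j$ is associated to $U_j$, and $\xi_j$ is the wave of length $L$ built from $U_j$ and $x_j$.

\begin{prop}\label{corr}
There is an absolute constant $s$ such that, for $n$ large, we have $\n X\leq1$ and
$$\re\ip Xu\geq s/4$$
for some unitary letter $u=\bar u$.
\end{prop}

\begin{proof}
Put $A_j=\xi_j+\xi_j^*$. Its operator norm is bounded in terms of $N$ only. Since $x_j$ is circular and free from the past, $Q(A_j)=2Q(\xi_j)$, and the linear term in \eqref{taylor} vanishes. Proposition \ref{wave} (ii) gives
$$\eta(U_{j+1})^2\leq\eta(U_j)^2+Ct\big(L^{-2}+\eta(U_j)^2\big)+O_N(t^{3/2}).$$

So for $n$ large all defects are at most $C/L$. By \eqref{density} we have $\n{\xi_j}\geq1-CN^{-2}$, and Proposition \ref{wave} (iv) gives
$$\Big\|\xi_j-\sum f_k\Theta_j^kx_j\Big\|_2\leq CN^{-1/10}.$$

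Martingale increments being orthogonal, we get $\n X\leq2\sqrt s$ and $\re\ip XM\geq s/2$, where $M=i\sqrt t\sum U_jA_j$. On the other hand
$$U_n=U_0+M-\frac t2\sum U_jA_j^2+O_N(\sqrt t).$$

The conditional expectation of $A_j^2$ on the past has type $(0,2)$, so by Proposition \ref{wave} (iii) it is at most $4$. Replacing each $A_j^2$ by this expectation changes the right term by a martingale of $2$-norm $O_N(\sqrt t)$. Since $X$ is orthogonal to $U_0$, we obtain
$$\re\ip X{U_n}\geq s/2-4s^{3/2}-O_N(\sqrt t).$$

This is at least $s/3$ for $s$ small and $n$ large. Finally $C/L\leq N^{-16/9}$, so Theorem \ref{stab} gives $u$ within $s/12$ of $U_n$.
\end{proof}

\begin{theo}\label{main}
For $N$ large we have
$$C^{-1}N^{1/5}\leq h(L^\infty(O_N^+))<\infty$$
where $C$ is an absolute constant.
\end{theo}

\begin{proof}
Finiteness is the theorem of Brannan and Vergnioux \cite{bv}.

For the lower bound, we replace all circular generators by independent complex Gaussian $m\times m$ matrices, with entries of variance $1/(Nm)$. These converge in $*$-moments, in probability, to the generators (\cite{vdn}). Kaplansky's density theorem and a diagonal argument give random unitaries $U_0^{(m)}$, independent of the $x_j^{(m)}$, and random matrices $u^{(m)}$ with self-adjoint entries of norm at most $2$, such that $(U_0^{(m)},x_j^{(m)},u^{(m)})$ converges in the same sense to $(U_0,x_j,u)$.

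The wave is a polynomial in the entries of $U_j,U_j^*,x_j$, so \eqref{walk} makes sense for matrices, and defines $X^{(m)}$. Fix a small neighbourhood $\mathcal O$. With probability tending to $1$ the matrix $u^{(m)}$ is a microstate, and
$$\n{X^{(m)}}\leq2,\qquad\re\ip{X^{(m)}}{u^{(m)}}\geq s/5.$$

Let $Y$ be a deterministic matrix with $\n Y\leq2$. The operators $\Theta_j$ are unitary for matrices as well, and $\sum f_k\leq C\sqrt L$. So conditionally on the past, each increment of $\re\ip{X^{(m)}}Y$ is a centred Gaussian of variance at most $CtL/(Nm)^2$. Taking exponential moments gives
$${\mathbb P}\big(\re\ip{X^{(m)}}Y\geq s/10\big)\leq\exp\Big(-\frac{N^2m^2}{CL}\Big).$$

Take $\varepsilon=s/100$. The group $U(m)$ has an $\varepsilon$-net in operator norm with at most $e^{Cm^2}$ elements. So the microstates are covered by $e^{Cm^2}K_\varepsilon(\mathcal O,m)$ balls of radius $s/20$, whose centres satisfy $\n Y\leq2$. With probability tending to $1$, the above event occurs for one of these centres. Thus
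$$\liminf_{m\to\infty}\frac1{m^2}\log K_\varepsilon(\mathcal O,m)\geq\frac{N^2}{CL}-C.$$

This bound does not depend on $\mathcal O$, and gives the result.
\end{proof}

\begin{coro}
For each $N\geq3$ there are only finitely many $N'$ such that $L^\infty(O_{N'}^+)\simeq L^\infty(O_N^+)$. In particular these factors fall into infinitely many isomorphism classes.
\end{coro}

\begin{proof}
The entropy is finite for every $N\geq3$ by \cite{bv}, and it tends to infinity with $N$.
\end{proof}

\begin{coro}
For $N$ large the factors $L^\infty(O_N^+)$ and $L^\infty(S_{N^2}^+)$ have trivial fundamental group.
\end{coro}

\begin{proof}
Hayes, Jekel and Kunnawalkam Elayavalli prove in \cite{hjk} the formula $h(M^t)=t^{-2}h(M)$, for any ${\rm II}_1$ factor $M$ and $t>0$. So it is enough to check that $0<h<\infty$. For $O_N^+$ this is Theorem \ref{main}.

For $S_{N^2}^+$ finiteness is proved in \cite{behy}. The solution of the Peterson-Thom conjecture (\cite{ha2}, together with \cite{bec} or \cite{boc}) shows that any non-amenable subfactor of a free group factor has positive $1$-bounded entropy. By Theorem \ref{emb} this applies to $L^\infty(S_{N^2}^+)$.
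\end{proof}

The exponent $1/5$ comes from our choice of parameters, and we expect the true order of the entropy to be $N^2$. Separating all pairs of factors would require a much finer computation. Small values of $N$, and $S_n^+$ with $n$ not a square, are also left open.

\end{document}
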